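\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prp}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\NW}{\boldsymbol{N\!W}}
\newcommand{\nw}{\mathcal{NW}}
\newcommand{\FF}{\boldsymbol F}
\newcommand{\ca}{\mathcal A}
\newcommand{\cb}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\ce}{\mathcal E}
\newcommand{\cg}{\mathcal G}
\newcommand{\cn}{\mathcal N}
\newcommand{\co}{\mathcal O}
\newcommand{\cp}{\mathcal P}
\newcommand{\cq}{\mathcal Q}
\newcommand{\ct}{\mathcal T}
\newcommand{\cv}{\mathcal V}
\newcommand{\cz}{\mathcal Z}
\newcommand{\ZZ}{\mathbf Z}
\newcommand{\Rep}{\mathbf{Rep}}
\newcommand{\VB}{\mathbf{VB}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\gr}{\mathrm{gr}}
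\newcommand{\perf}{\mathrm{perf}}
\newcommand{\et}{\mathrm{et}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\spc}{\mathrm{Spec}\,}
\newcommand{\wt}{\widetilde}
\newcommand{\aro}{\longrightarrow}
\newcommand{\ot}{\otimes}
\newcommand{\ph}{\varphi}

\begin{document}

\title[The fundamental group scheme of a smooth curve]{The fundamental group scheme of a smooth curve and non-commutative Witt vectors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth projective curve of genus at least two over an algebraically closed field of characteristic $p>0$. We describe Nori's fundamental group scheme $\pi(X)$ in terms of the Jacobian and the \'etale fundamental group of $X$. It is an extension of the infinitesimal Tate module of the Jacobian by the amalgamated product $\pi^{\et}(X)\star\FF$, where $\FF$ is freely generated by countably many non-commutative Witt group schemes of infinite length, and so does not depend on $X$. It follows that the commutator subgroup of $\pi(X)$ is projective and that its identity component is isomorphic to $\FF$.
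\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth projective curve over an algebraically closed field $k$ of characteristic $p>0$. The torsors over $X$ under finite group schemes are classified by Nori's fundamental group scheme $\pi(X)$ \cite{No76,No82}. Its largest pro-\'etale quotient is Grothendieck's group $\pi^{\et}(X)$, and this paper is about the rest of it. In genus one, $\pi(X)$ is the inverse limit of the torsion subgroup schemes of $X$ \cite{No83}. From genus two onwards, what is known either concerns small quotients or is qualitative. The largest abelian quotient is given by the Jacobian \cite{No83,An11}, and the largest unipotent quotient is dual to a ring of non-commutative power series \cite[Chapter IV]{No82}. The \'etale and infinitesimal parts interact in a complicated way \cite{EHS08,HdS18}, and the formation of $\pi(X)$ need not commute with extensions of $k$ \cite{Pa07}. Smooth varieties with a prescribed finite fundamental group scheme have recently been constructed \cite{Ba26}, but we know of no description of the infinitesimal part of $\pi(X)$ for any smooth curve of genus at least two.

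Singular varieties have proved more tractable. Hai, dos Santos and Thinh \cite{HdST25} start from a variety with trivial fundamental group scheme and pinch a finite subscheme to a reduced one. They show that the fundamental group scheme of the result is an amalgamated product of copies of $\widehat\ZZ$ and of the \emph{infinitesimal non-commutative Witt group schemes} $\NW_\ell$, whose Hopf algebras go back to Ditters and Newman \cite{Dit69,Ne74}. In their work the $\NW_\ell$ are created by the singularities. We prove that the same group schemes govern \emph{every smooth projective curve of genus $g\ge2$}.

To state the result, we need two group schemes. The first is the infinitesimal Tate module of the Jacobian $J$ of $X$,
\[
T=\ker(J^{\perf}\aro J),
\]
which is the largest abelian local quotient of $\pi(X)$. For example, $T\simeq(\varprojlim\mu_{p^n})^g$ if $X$ is ordinary. The second depends only on $k$:
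\[
\FF=\varprojlim_m\ \underbrace{\NW_\infty\star\cdots\star\NW_\infty}_{m},\qquad\text{where}\quad\NW_\infty=\varprojlim_\ell\NW_\ell.
\]
Our main result, Theorem \ref{main}, gives \emph{exact sequences}
\[
\boxed{1\aro\pi^{\et}(X)\star\FF\aro\pi(X)\aro T\aro1}
\]
and
\[
\boxed{1\aro\FF\aro\pi(X)\aro\pi^{\et}(X)\times T\aro1.}
\]
There is no restriction on $p$, on the cardinality of $k$, or on the curve. Thus the part of $\pi(X)$ which is seen neither by \'etale covers nor by the Jacobian is free, and is the same for all curves of genus at least two. We do not determine the classes of these extensions, and we say nothing new about $\pi^{\et}(X)$.

One consequence is that the commutator subgroup of $\pi(X)$ is projective and has identity component $\FF$ (Corollary \ref{commutator}). This is an infinitesimal counterpart of the freeness of the commutator subgroup of a surface group, of Shafarevich's conjecture on the Galois group of $\mathbf Q^{\mathrm{ab}}$, and of Kumar's theorem on the \'etale fundamental group of an affine curve \cite{Ku06,Ku09}.

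The proof takes place on the $T$-torsor $Y=X\times_JJ^{\perf}$. This is a very non-reduced scheme, and its nilpotents do the work that the singularities do in \cite{HdST25}. By \cite{ABETZ19}, representations of $\ker(\pi(X)\to T)$ are vector bundles on $Y$. Three properties of $Y$ allow us to list these bundles. First, $Y_{\mathrm{red}}$ is perfect, so that only \'etale monodromy survives on it. Second, the conormal bundle of $X$ in $J$ is negative, so that a gluing matrix on $Y$ has a \emph{unique} factorisation in the manner of Birkhoff. Third, Frobenius is surjective on $\co_Y$, so that the middle factor can be assembled from Ditters' curves; this is what makes the list compatible with tensor products. The use of a tower of isogenies to make Frobenius surjective is borrowed from $p$-adic geometry, cf. \cite{BGH18}.

The paper is arranged as follows. Section \ref{subsidiary} constructs $\FF$ and collects the results we quote. Section \ref{thickening} introduces $Y$ and proves the vanishing statements. In Section \ref{bundles} we translate representations into vector bundles and these into gluing matrices. Section \ref{additive} solves the additive version of the factorisation problem. The multiplicative version, and with it the main theorem, is obtained in Section \ref{description}. Section \ref{embedding} treats embedding problems and the commutator subgroup.

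\subsection*{Some notations and conventions}
\begin{enumerate}
\item The field $k$ is algebraically closed of characteristic $p>0$, and $\Fr$ is the absolute Frobenius morphism.
\item Group schemes are affine over $k$, and a \emph{surjection} is a faithfully flat homomorphism. A group scheme is \emph{local} if it has only one point. Pro-finite groups are regarded as group schemes. We write $\Rep(G)$ for the category of finite dimensional representations of $G$, and $\VB(Z)$ for that of vector bundles on a scheme $Z$.
\item For an integral $k$-scheme $Z$ and a power $q$ of $p$, we let $Z^{1/q}$ be the $k$-scheme $(Z,\co_Z^{1/q})$, and $Z^{\perf}=\varprojlim Z^{1/q}$. Over a perfect scheme, a torsor under a finite local group scheme has exactly one section. By uniqueness, the same holds for inverse limits of such torsors.
\item $X$ is a smooth, connected and projective curve of genus $g\ge2$, with a base point $x_0\in X(k)$. We put $\pi(X)=\pi(X,x_0)$ and $\Gamma=\pi^{\et}(X,x_0)$. The universal pointed torsors under these are $X^{\mathrm N}\to X$ and $\wt X\to X$. Recall that $\Gamma$ is topologically finitely generated.
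\item $\Delta$ is a closed subgroup of $\Gamma$, and $X_\Delta=\wt X/\Delta$. To $W\in\Rep(\Delta)$ we attach the vector bundle $\ce_W=(W\ot\co_{\wt X})^\Delta$ on $X_\Delta$. Pull-backs of sheaves are often left implicit.
\end{enumerate}

\section{Subsidiary material}\label{subsidiary}

\subsection{The group schemes $\NW_\infty$ and $\FF$}\label{witt}

The amalgamated product $G\star H$ is the coproduct in the category of group schemes. A representation of it is a vector space carrying a representation of $G$ and one of $H$, with no compatibility between them \cite{DW23}, \cite[Section 2.1]{HdST25}.

Let $\cz$ be the free associative $k$-algebra on $Z_1,Z_2,\ldots$, graded by $\deg Z_i=i$, and put $Z_0=1$. It is a cocommutative Hopf algebra with comultiplication $Z_n\mapsto\sum_iZ_i\ot Z_{n-i}$. Let $\cz(m)$ be the subalgebra generated by $Z_1,\ldots,Z_m$. A \emph{curve} of length $m\le\infty$ in a Hopf algebra is a sequence $1=c_0,c_1,\ldots,c_m$ obeying the same comultiplication formula, or equivalently a morphism of Hopf algebras with source $\cz(m)$.

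\begin{thm}[{Ditters \cite[2.1.4, 3.1.2]{Dit69}, see \cite[Section 7.1]{HdST25}}]\label{ditters}
There is a curve $(E_j)_{j\ge0}$ in $\cz$ such that:
\begin{enumerate}
\item[(a)] $E_j$ is homogeneous of degree $j$;
\item[(b)] $E_{p^i}-Z_{p^i}\in\cz(p^i-1)$ for all $i\ge0$;
\item[(c)] for $j<p^\ell$, the element $E_j$ lies in the subalgebra $\nw_\ell$ generated by $E_1,E_p,\ldots,E_{p^{\ell-1}}$.
\end{enumerate}
Up to isomorphism, the Hopf algebra $\nw_\ell$ does not depend on the choice of such a curve.
\end{thm}

By (b), the algebra $\nw_\ell$ is \emph{free} on $E_1,\ldots,E_{p^{\ell-1}}$. Following \cite{HdST25}, let $\NW_\ell$ be the spectrum of the Hopf dual of $\nw_\ell$. It is a local group scheme of height at most $\ell$, and its representations are the finite dimensional $\nw_\ell$-modules.

We arrange these group schemes in a tower. Let $v:\cz\to\cz$ be the morphism of Hopf algebras $Z_j\mapsto Z_{j/p}$, where a term with a non-integral index is zero. Let $E^{(\ell)}$ be the curve obtained from $E$ by extracting $p^\ell$th roots of all coefficients. It still satisfies (a)--(c), and \emph{from now on we use $E^{(\ell)}$ to define $\nw_\ell$}. The Verschiebung of $\cz$ is a $p^{-1}$-linear ring endomorphism sending $c_j$ to $c_{j/p}$ for every curve $(c_j)$ \cite[Chapter 2, Section 5.3]{Ab80}. Applied to the curve $(Z_j)$, this shows that the Verschiebung is the composite of $v$ with the extraction of $p$th roots of coefficients. Applied to $E^{(\ell)}$, it then gives
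\begin{equation}\label{ver}
v\big(E^{(\ell+1)}_j\big)=E^{(\ell)}_{j/p}.
\end{equation}
So $v$ maps $\nw_{\ell+1}$ onto $\nw_\ell$ and defines a surjection $\NW_{\ell+1}\to\NW_\ell$.

\begin{dfn}
Put $\NW_\infty=\varprojlim_\ell\NW_\ell$. Given a countably infinite set $B$, let $\FF$ be the inverse limit of the amalgamated products $\bigstar_{b\in B'}\NW_\infty$ over the finite subsets $B'\subset B$, the transition maps killing the extra factors. Write $\iota_b:\NW_\infty\to\FF$ for the inclusion of the $b$th factor.
\end{dfn}

A \emph{string of roots} in a commutative $k$-algebra $R$ is a sequence $\ph=(\ph_i)_{i\ge1}$ with $\ph_1^p=0$ and $\ph_{i+1}^p=\ph_i$.

\begin{lem}\label{exponential}
\begin{enumerate}
\item A representation of $\NW_\infty$ is the same thing as a finite dimensional vector space $V$ with arbitrary endomorphisms $x_1,x_2,\ldots$, almost all zero. Hence a representation of $\FF$ is such a space with arbitrary endomorphisms $(x_{b,i})_{b\in B,\,i\ge1}$, almost all zero.
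\item To each string of roots $\ph$ in $R$ is attached a point $E(\ph)\in\NW_\infty(R)$. On the representations with $x_i=0$ for $i>\ell$, it acts by
\[
1+\sum_{i=1}^\ell x_i\ot\ph_i+P_\ell(x_1\ot\ph_1,\ldots,x_\ell\ot\ph_\ell),
\]
where $P_\ell$ is a fixed non-commutative polynomial over $k$ with no terms of degree less than two.
\end{enumerate}
\end{lem}

\begin{proof}
On an $\nw_\ell$-module, let $x_i$ be the action of $E^{(\ell)}_{p^{\ell-i}}$ if $i\le\ell$, and zero otherwise. By \eqref{ver} this is unchanged when $\ell$ increases, and (1) follows from the freeness of $\nw_\ell$. Since $\ph_\ell^{p^\ell}=0$, the element
\[
\sum_{0\le j<p^\ell}E_j^{(\ell)}\ot\ph_\ell^j\ \in\ \nw_\ell\ot R
\]
is group-like. These elements are compatible by \eqref{ver}, so they define a point $E(\ph)$. The formula follows from (a) and (c), because $\ph_i=\ph_\ell^{p^{\ell-i}}$.
\end{proof}

\subsection{Discrete modules}\label{discrete}

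By a $\Delta$-module we mean a union of finite dimensional representations of $\Delta$. Such a module $M$ is injective if and only if $\Hom_\Delta(-,M)$ is exact on $\Rep(\Delta)$. An injective module is the injective hull of its socle, so it is determined by the dimensions of $\Hom_\Delta(W,M)$ for simple $W$. The module $C(\Delta)$ of locally constant functions $\Delta\to k$, with the left translation action, is injective. The invariants of $W\ot C(\Delta)$ are the functions $\sigma\mapsto\sigma w$ with $w\in W$; thus $(W\ot C(\Delta))^\Delta=W$.

The projection of $\Gamma$ onto its space of $\Delta$-cosets has a continuous section \cite[I.1.2]{Se97}. Consequently $C(\Gamma)$ is, as a $\Delta$-module, a non-empty and at most countable direct sum of copies of $C(\Delta)$.

We shall use van der Put's expansion of a locally constant function. Choose open normal subgroups $\Delta=\Delta_0\supset\Delta_1\supset\cdots$ with trivial intersection, and sets of representatives $\{1\}=\Xi_0\subset\Xi_1\subset\cdots$ for the quotients $\Delta/\Delta_m$. Put $\Xi=\bigcup\Xi_m$. For $\sigma\in\Xi_m\smallsetminus\Xi_{m-1}$, let $\sigma^-\in\Xi_{m-1}$ represent $\sigma\Delta_{m-1}$, let $f_\sigma$ be the characteristic function of $\sigma\Delta_m$, and put $\delta_\sigma=\sigma-\sigma^-\in\ZZ[\Delta]$. Put also $f_1=1$ and $\delta_1=1$. Telescoping gives, for $w\in W\in\Rep(\Delta)$, the finite expansion
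\begin{equation}\label{put}
(\sigma\mapsto\sigma w)=\sum_{\sigma\in\Xi}\delta_\sigma(w)\ot f_\sigma.
\end{equation}

\subsection{Essentially finite bundles}

We rely on the following known facts.

\begin{thm}\label{quoted}
\begin{enumerate}
\item A homomorphism from $\pi(X)$ to a finite group scheme is surjective if and only if the corresponding torsor $P$ has $H^0(P,\co_P)=k$.
\item Let $H\subset\pi(X)$ be a closed subgroup scheme of finite index, and $f:Z=X^{\mathrm N}/H\to X$ the associated cover. Then the $H$-torsor $X^{\mathrm N}\to Z$ identifies $\Rep(H)$ with the full subcategory of those $\cv\in\VB(Z)$ for which $f_*\cv$ is essentially finite.
\item A vector bundle on $X$ is essentially finite if it becomes an iterated extension of trivial bundles on some smooth projective curve finite over $X$.
\end{enumerate}
\end{thm}

Parts (1) and (2) are in \cite[Theorem I and Corollary I]{ABETZ19}. For (3), an iterated extension of trivial bundles is trivialised by a finite torsor \cite[Chapter IV, Proposition 3]{No82}, and a bundle on $X$ trivialised by a proper surjective morphism is essentially finite \cite{BdS11}.

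\section{Thickening a curve inside its Jacobian}\label{thickening}

\subsection{The scheme $Y$}

Embed $X$ in its Jacobian $J$ so that $x_0$ goes to the origin. The morphism $J^{1/p^n}\to J$ is an isogeny; let $T_n$ be its kernel and put
\[
Y_n=X\times_JJ^{1/p^n},\qquad Y=\varprojlim Y_n,\qquad T=\varprojlim T_n.
\]
Then $Y\to X$ is a pointed $T$-torsor, and so defines a homomorphism $\pi(X)\to T$. We have $(Y_n)_{\mathrm{red}}=X^{1/p^n}$ and $Y_{\mathrm{red}}=X^{\perf}$. We regard $\ca_n=\co_{Y_n}$ and $\ca=\co_Y=\bigcup\ca_n$ as quasi-coherent $\co_X$-algebras, and denote their nilradicals by $\cn_n$ and $\cn$.

Let $\spc A\subset X$ be an open subset on which the conormal bundle $\cC$ of $X$ in $J$ is free. As $X$ and $J$ are smooth, the completion of $J$ along $\spc A$ is the formal spectrum of $A[[z_1,\ldots,z_{g-1}]]$. Over this open set, therefore,
\begin{equation}\label{local}
\ca=A^{\perf}\big[z_1^{1/p^\infty},\ldots,z_{g-1}^{1/p^\infty}\big]/(z_1,\ldots,z_{g-1})=\bigoplus_\alpha A^{\perf}z^\alpha,
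\end{equation}
where the entries of $\alpha$ range over $\ZZ[1/p]\cap[0,1)$. The subalgebra $\ca_n$ is the sum of the $A^{1/p^n}z^\alpha$ with $p^n\alpha$ integral.

For a real number $a>0$, define the ideal
\[
\ca_{\ge a}=\bigcup_n\cn_n^{\lceil ap^n\rceil}.
\]
In \eqref{local} it is spanned by the $z^\alpha$ with $|\alpha|=\sum\alpha_s\ge a$. Hence
\begin{equation}\label{filtration}
\ca_{\ge a}\,\ca_{\ge a'}\subset\ca_{\ge a+a'},\qquad\ca_{\ge g-1}=0,\qquad\bigcup_{a>0}\ca_{\ge a}=\cn.
\end{equation}
For a submodule $\cg\subset\ca$ we put $\cg_{\ge a}=\cg\cap\ca_{\ge a}$ and $\gr_a\cg=\cg_{\ge a}/\bigcup_{a'>a}\cg_{\ge a'}$.

Let $\cp$ be the kernel of $\Fr:\ca\to\ca$, and $\cp_n=\cp\cap\ca_n$. In \eqref{local}, the ideal $\cp$ is spanned by the $z^\alpha$ having some $\alpha_s\ge1/p$. The same local description gives exact sequences of $\co_X$-modules
\begin{equation}\label{frobenius}
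0\aro\cp_{\ge a}\aro\ca_{\ge a}\stackrel{\Fr}\aro\Fr_*\ca_{\ge pa}\aro0.
\end{equation}

\subsection{Negativity}

\begin{lem}\label{flag}
For some $e\ge0$, the pull-back of $\cC$ to $X^{1/p^e}$ is an iterated extension of line bundles of negative degree.
\end{lem}

\begin{proof}
The bundle $\cC$ is the kernel of $H^0(\Omega_X^1)\ot\co_X\to\Omega^1_X$. A non-zero form has finitely many zeros, so the map from the space of lines in $\cC$ to the space of lines in $H^0(\Omega^1_X)$ is finite. Thus $\cC^\vee$ is ample. If $\cv\ne0$ is any ample bundle on $X$, then $\deg\cv>0$, and $(\Fr^{e*}\cv)(-x_0)$ has a non-zero section for large $e$ by Riemann--Roch. Then $\Fr^{e*}\cv$ has a line subbundle of positive degree, and the quotient is again ample. We conclude by induction on the rank and by dualising.
\end{proof}

Fix such an $e$. Say that a vector bundle $\ct$ on $X^{1/p^n}$ is \emph{bounded by $r$} if its pull-back to $X^{1/p^{n+e}}$ is an iterated extension of line bundles of degree at most $r$. If this holds with $r<0$, then every non-zero subbundle of $\ct$ has negative degree, and, viewing $\ct$ as an $\co_X$-module, we have $H^0(\wt X,\ct)=0$.

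\begin{prp}\label{negativity}
\begin{enumerate}
\item For $a>0$, the sheaf $\gr_a\ca_n$ is a vector bundle on $X^{1/p^n}$ bounded by $-ap^n$. In particular $H^0(\wt X,\gr_a\ca_n)=0$.
\item There is an $n_0\ge1$ such that $H^0(\wt X,\gr_a\ca_{n+1}/\gr_a\ca_n)=0$ for all $n\ge n_0$ and $a\ge1/p$.
\end{enumerate}
\end{prp}

\begin{proof}
Let $\cC_n$ be the conormal bundle of $X^{1/p^n}$ in $J^{1/p^n}$, and let $\cb_n=\co_X^{1/p^{n+1}}/\co_X^{1/p^n}$. Raising to the power $p^n$ identifies the scheme $X^{1/p^n}$ with $X$, and the bundles $\cC_n$, $\cb_n$ with $\cC$, $\cb_0$. So $\cC_n$ is bounded by $-1$, and $\cb_n$ is bounded by an integer $d$ independent of $n$.

(1) The sheaf $\gr_a\ca_n$ vanishes unless $j=ap^n$ is an integer. In that case it equals $\cn_n^j/\cn_n^{j+1}$, which is the degree $j$ part of the quotient of $\mathrm{Sym}\,\cC_n$ by the $p^n$th powers of local sections of $\cC_n$. This construction commutes with pull-back. Pull back to $X^{1/p^{n+e}}$, and let $L_1,\ldots,L_{g-1}$ be the negative line bundles filtering $\cC_n$. Take local bases adapted to the filtration and order their monomials lexicographically. This filters $\gr_a\ca_n$ by the line bundles
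\[
\textstyle\bigotimes_sL_s^{m_s},\qquad0\le m_s<p^n,\quad\sum_sm_s=j,
\]
and each has degree at most $-j$.

(2) By (1) we may assume that $j=ap^n$ is an integer. Let $\ct'$ be the $\co_X^{1/p^{n+1}}$-submodule of $\gr_a\ca_{n+1}$ generated by $\gr_a\ca_n$. It is the pull-back of $\gr_a\ca_n$ to $X^{1/p^{n+1}}$. In any local basis of $\cC_{n+1}$, before or after a pull-back, it is spanned by the monomials which are $p$th powers. The argument of (1), applied to the remaining monomials, shows that $\gr_a\ca_{n+1}/\ct'$ is bounded by $-pj$. On the other hand, $\ct'/\gr_a\ca_n=\gr_a\ca_n\ot\cb_n$ is a bundle on $X^{1/p^n}$ bounded by $d-j\le d-p^{n-1}$. It suffices to take $p^{n_0-1}>d$.
\end{proof}

\begin{cor}\label{surjective}
The homomorphism $\pi(X)\to\Gamma\times T$ is surjective.
\end{cor}

\begin{proof}
Let $X'\to X$ be a connected finite \'etale Galois cover. By Proposition \ref{negativity}(1) we have $H^0(X',\cn_n)=0$, so $H^0(X'\times_XY_n,\co)=k$. Apply Theorem \ref{quoted}(1).
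\end{proof}

\section{Vector bundles on the thickened curve}\label{bundles}

\subsection{The group scheme $K_\Delta$}

\begin{dfn}
Let $K_\Delta\subset\pi(X)$ be the inverse image of $\Delta\times\{1\}\subset\Gamma\times T$, and let $Y_\Delta=X_\Delta\times_XY$.
\end{dfn}

By Corollary \ref{surjective}, $X^{\mathrm N}\to Y_\Delta$ is a $K_\Delta$-torsor. The reduced scheme of $Y_\Delta$ is $X_\Delta^{\perf}$.

\begin{prp}\label{dictionary}
The torsor $X^{\mathrm N}\to Y_\Delta$ identifies $\Rep(K_\Delta)$ with the full subcategory of $\VB(Y_\Delta)$ formed by the bundles whose restriction to $X_\Delta^{\perf}$ is isomorphic to $\ce_V$ for some $V\in\Rep(\Delta)$.
\end{prp}

\begin{proof}
As $H^0(\wt X^{\perf},\co)=k$, Galois descent shows that a bundle satisfies the stated condition if and only if it becomes trivial on $\wt X^{\perf}$.

For an open subgroup $\Delta'\supset\Delta$ of $\Gamma$ and $n\ge0$, let $H_{\Delta',n}\subset\pi(X)$ be the inverse image of $\Delta'\times\{1\}\subset\Gamma\times T_n$. The associated cover is $Z_{\Delta',n}=X_{\Delta'}\times_XY_n$. Since $K_\Delta=\bigcap H_{\Delta',n}$ and $Y_\Delta=\varprojlim Z_{\Delta',n}$, we have
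\[
\Rep(K_\Delta)=\varinjlim\Rep(H_{\Delta',n}),\qquad\VB(Y_\Delta)=\varinjlim\VB(Z_{\Delta',n}).
\]
Full faithfulness now follows from Theorem \ref{quoted}(2). The morphism $X^{\mathrm N}\to\wt X\times_XY$ is a torsor under a local pro-finite group scheme, so it has a section over $\wt X^{\perf}$. Hence the bundles attached to representations are trivial on $\wt X^{\perf}$.

Conversely, let $\cv\in\VB(Y_\Delta)$ be trivial on $\wt X^{\perf}$. It descends to some $Z=Z_{\Delta',n}$, and it is trivial on $X''=(X')^{1/q}$ for some $q\ge p^n$ and some finite \'etale Galois cover $X'\to X$ dominating $X_{\Delta'}$. The scheme $X''\times_XZ$ is a disjoint union of copies of $X''\times T_n$. The reduced scheme of each copy maps to $Z$ by the given map $X''\to Z$ composed with a deck transformation, so $\cv$ is trivial on it. Let $f:Z\to X$ be the projection. Filtering by the powers of the maximal ideal of $\co(T_n)$, we see that the pull-back of $f_*\cv$ to $X''$ is an iterated extension of trivial bundles. By Theorem \ref{quoted}(3) and (2), $\cv$ comes from a representation.
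\end{proof}

\subsection{Patching}\label{patching}

Put
\[
U=X\smallsetminus\{x_0\},\qquad S=\spc\co^{\mathrm h}_{X,x_0},\qquad S^*=U\times_XS,
\]
where h denotes henselisation. These schemes are affine. By Nisnevich descent and a passage to the limit, a vector bundle on $Y_\Delta$ is the same thing as a pair of vector bundles on $Y_\Delta\times_XU$ and $Y_\Delta\times_XS$, together with an isomorphism over $Y_\Delta\times_XS^*$.

For a quasi-coherent $\co_X$-module $\cg$, for $Z\in\{U,S,S^*\}$ and for $W\in\Rep(\Delta)$, put
\[
\cg[Z]=H^0(\wt X\times_XZ,\cg),\qquad
\cg[Z;W]=(W\ot\cg[Z])^\Delta=H^0(X_\Delta\times_XZ,\ce_W\ot\cg).
\]
These are exact functors of $\cg$ and of $W$. Taking $\Delta=\Gamma$, we see that \emph{$\cg[Z]$ is an injective $\Gamma$-module}. The Mayer--Vietoris sequence reads
\begin{equation}\label{mv}
0\to H^0(\wt X,\cg)\to\cg[U]\oplus\cg[S]\to\cg[S^*]\to H^1(\wt X,\cg)\to0,
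\end{equation}
and after a change of sign we take the middle arrow to be the sum of the restrictions.

As $S$ is strictly henselian, $\wt X\times_XS\simeq\Gamma\times S$. By Section \ref{discrete} we may fix a section $\eta$ of the $\Delta$-torsor $\wt X\times_XS\to X_\Delta\times_XS$. It trivialises the bundles $\ce_W$ over $S$, compatibly with tensor products. Thus $\eta^*:\cg[S^*]\to\cg[S^*;k]$ induces an isomorphism
\begin{equation}\label{trivialisation}
\cg[S^*;W]\simeq W\ot\cg[S^*;k],
\end{equation}
which we treat as an identification. From now on $R=\ca[S^*;k]$ is the ring of functions of $Y_\Delta\times_XS^*$, and $R_{\ge a}=\ca_{\ge a}[S^*;k]$.

\section{The additive decomposition}\label{additive}

We look for a complement to $\cn[U;W]\oplus\cn[S;W]$ in $\cn[S^*;W]$. It has to be functorial in $W$ and to respect both the filtration and Frobenius. We begin with the kernel of Frobenius and then extract roots.

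\subsection{The kernel of Frobenius}

The following lemma is of a well-known type, cf. \cite{Na84}.

\begin{lem}\label{cofree}
Let $\cq$ be a coherent $\co_X$-module with $H^0(\wt X,\cq)=0$. Then $\cq[U]\oplus\cq[S]\to\cq[S^*]$ is injective, and its image has a $\Gamma$-stable complement isomorphic to a sum of $-\chi(X,\cq)$ copies of $C(\Gamma)$.
\end{lem}

\begin{proof}
The map is injective by \eqref{mv}. Its source and target are injective modules, so there is a complement $M$, itself injective. Let $W\in\Rep(\Gamma)$. The Mayer--Vietoris sequence on $X$ gives $\Hom_\Gamma(W,M)=H^1(X,\ce_W^\vee\ot\cq)$. The sheaf $\ce_W^\vee\ot\cq$ has no sections and $\deg\ce_W=0$, so this space has dimension $-\chi(X,\cq)\dim W$. These dimensions determine $M$.
\end{proof}

\begin{prp}\label{kernel}
There are a countably infinite set $B$, numbers $w_b\in[1/p,g-1)$ and $\Delta$-linear maps $\lambda_b:C(\Delta)\to\cp_{\ge w_b}[S^*]$, for $b\in B$, such that
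\[
\cp_{\ge a}[U]\ \oplus\bigoplus_{w_b\ge a}C(\Delta)\ \oplus\ \cp_{\ge a}[S]\aro\cp_{\ge a}[S^*]
\]
is bijective for every $a>0$.
\end{prp}

\begin{proof}
By Section \ref{discrete} it is enough to treat $\Delta=\Gamma$. Take $n_0$ as in Proposition \ref{negativity}, and in this proof read $\cp_{n_0-1}$ as zero. For $m\ge n_0$ and $w>0$, put
\[
\cq_{m,w}=\gr_w\cp_m/\gr_w\cp_{m-1}.
\]
This coherent sheaf vanishes unless $w\in p^{-m}\ZZ\cap[1/p,g-1)$. By \eqref{local} it embeds in $\gr_w\ca_m/\gr_w\ca_{m-1}$ if $m>n_0$, and in $\gr_w\ca_m$ if $m=n_0$. So it has no sections on $\wt X$. Let $M_{m,w}\subset\cq_{m,w}[S^*]$ be a complement as in Lemma \ref{cofree}.

The surjection $(\cp_m)_{\ge w}[S^*]\to\cq_{m,w}[S^*]$ has a kernel of the form $\cg[S^*]$, which is injective. It therefore splits, and we may lift $M_{m,w}$ equivariantly to $(\cp_m)_{\ge w}[S^*]$. Write each $M_{m,w}$ as a sum of copies of $C(\Gamma)$. Let $B$ be the set of all these copies, let $\lambda_b$ be the chosen lift of the copy $b$, and put $w_b=w$ if $b$ comes from $M_{m,w}$.

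Fix $a>0$ and $n\ge n_0$. The subsheaves
\[
(\cp_{m-1})_{\ge a}+(\cp_m)_{\ge w},\qquad n_0\le m\le n,\quad w\ge a,
\]
form a finite filtration of $(\cp_n)_{\ge a}$ with successive quotients $\cq_{m,w}$. By induction along it and the five lemma,
\[
(\cp_n)_{\ge a}[U]\ \oplus\bigoplus_{m\le n,\ w\ge a}M_{m,w}\ \oplus\ (\cp_n)_{\ge a}[S]\aro(\cp_n)_{\ge a}[S^*]
\]
is bijective. Now take the union over $n$.

It remains to see that $B$ is infinite. The number of copies with $m\le n$ is $-\chi(\cp_n)=-\sum_w\chi(\gr_w\cp_n)$. Each non-zero $\gr_w\cp_n$ is a subbundle of $\gr_w\ca_n$ on $X^{1/p^n}$, so it has negative degree and negative Euler characteristic. The monomials $z_1^w$ show that there are at least $p^n-p^{n-1}$ such $w$.
\end{proof}

\subsection{Extracting roots}

Put $w_{b,i}=w_b/p^{i-1}$ for $i\ge1$. For $b\in B$ and $\sigma\in\Xi$, the element
\[
\ph_{b,\sigma,1}=\eta^*\lambda_b(f_\sigma)\in R_{\ge w_b}
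\]
has $p$th power zero. By \eqref{frobenius} we can extend it to a string of roots $\ph_{b,\sigma}=(\ph_{b,\sigma,i})_{i\ge1}$ with
\begin{equation}\label{weights}
\ph_{b,\sigma,i}\in R_{\ge w_{b,i}}.
\end{equation}
Given $W\in\Rep(\Delta)$ and $a>0$, define
\[
D_a(W)=\ca_{\ge a}[U;W]\ \oplus\bigoplus_{w_{b,i}\ge a}W\ \oplus\ \ca_{\ge a}[S;W],
\]
and let $\Theta:D_a(W)\to W\ot R_{\ge a}$ be the map
\[
\Theta\big(u,(x_{b,i}),u'\big)=u+\sum_{b,i}\sum_{\sigma\in\Xi}\delta_\sigma(x_{b,i})\ot\ph_{b,\sigma,i}+u'.
\]
The sum is finite, as almost all $\delta_\sigma$ act as zero on $W$.

\begin{prp}\label{linear}
The map $\Theta:D_a(W)\to W\ot R_{\ge a}$ is bijective for all $W$ and all $a>0$.
\end{prp}

\begin{proof}
Both sides vanish if $a\ge g-1$. It therefore suffices to deduce the statement for $(W,a)$ from the statement for $(W^{(p)},pa)$. Here $W^{(p)}$ is the Frobenius twist, which comes with a $p$-linear and $\Delta$-equivariant bijection $W\to W^{(p)}$, $x\mapsto x^{(p)}$.

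We have $\Fr^*\ce_W=\ce_{W^{(p)}}$, and $\Fr_*$ commutes with \'etale base change. Hence \eqref{frobenius} gives exact sequences
\[
0\aro\cp_{\ge a}[Z;W]\aro\ca_{\ge a}[Z;W]\stackrel F\aro\ca_{\ge pa}[Z;W^{(p)}]\aro0
\]
for $Z\in\{U,S,S^*\}$, with $F(x\ot r)=x^{(p)}\ot r^p$. Define $F:D_a(W)\to D_{pa}(W^{(p)})$ by these maps on the outer summands, and by $(x_{b,i})\mapsto(x_{b,i+1}^{(p)})$ on the middle one. It is surjective. It commutes with $\Theta$, since the $\ph_{b,\sigma}$ are strings of roots and the $\delta_\sigma$ have integer coefficients. On the kernels of $F$, the map $\Theta$ induces
\[
\cp_{\ge a}[U;W]\ \oplus\bigoplus_{w_b\ge a}W\ \oplus\ \cp_{\ge a}[S;W]\aro\cp_{\ge a}[S^*;W].
\]
By \eqref{put} and \eqref{trivialisation}, this is the result of applying $(W\ot-)^\Delta$ to the bijection of Proposition \ref{kernel}. The five lemma finishes the proof.
\end{proof}

\section{Description of $\pi(X)$}\label{description}

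\subsection{The universal gluing matrix}

Index the factors of $\FF$ by the set $B$ of Proposition \ref{kernel}. By Lemma \ref{exponential}, a representation of $\Delta\star\FF$ is a pair $(V,x)$, where $V\in\Rep(\Delta)$ and $x=(x_{b,i})$ is any family of $k$-linear endomorphisms of $V$, almost all zero.

For $b\in B$ and $\sigma\in\Xi$, put $\varepsilon_{b,\sigma}=\iota_bE(\ph_{b,\sigma})\in\FF(R)$. In the group $(\Delta\star\FF)(R)$, define
\[
c_{b,1}=\varepsilon_{b,1},\qquad
c_{b,\sigma}=\big(\sigma\,\varepsilon_{b,\sigma}\,\sigma^{-1}\big)\big(\sigma^-\varepsilon_{b,\sigma}\,(\sigma^-)^{-1}\big)^{-1}\quad(\sigma\ne1).
\]
The element $c_{b,\sigma}$ acts trivially on $(V,x)$ if all $x_{b,i}$ vanish, or if $\sigma$ and $\sigma^-$ have the same action on $V$. So only finitely many act non-trivially. After fixing a total order on $B\times\Xi$, the product
\[
c=\prod_{b,\sigma}c_{b,\sigma}
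\]
thus defines a tensor automorphism of the fibre functor, that is, a point of $(\Delta\star\FF)(R)$. Let $c(x)\in\mathrm{GL}(V\ot R)$ be its action on $(V,x)$. It is the identity modulo nilpotents.

\begin{prp}\label{birkhoff}
Let $V\in\Rep(\Delta)$ and $W=\mathrm{End}(V)$. Every element of $1+\cn[S^*;W]$ can be written in exactly one way as
\[
(1+u)\,c(x)\,(1+u'),
\]
with $u\in\cn[U;W]$, $u'\in\cn[S;W]$, and $x=(x_{b,i})$ a family of elements of $W$, almost all zero.
\end{prp}

\begin{proof}
Write $D_a=D_a(W)$ and $M_a=W\ot R_{\ge a}$. The triples $d=(u,x,u')$ form the group $D=\bigcup_{a>0}D_a$, and $\cn[S^*;W]=\bigcup_{a>0}M_a$. By Proposition \ref{linear}, $\Theta$ is an isomorphism between these groups carrying each $D_a$ onto $M_a$.

Expand the product using Lemma \ref{exponential}(2), and the geometric series for the inverses. We get
\[
(1+u)\,c(x)\,(1+u')=1+\Theta(d)+Q(d),
\]
where $Q(d)$ is a $k$-linear combination of products of at least two of the elements
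\[
u,\qquad u',\qquad\sigma(x_{b,i})\ot\ph_{b,\sigma,i},\qquad\sigma^-(x_{b,i})\ot\ph_{b,\sigma,i}.
\]
For any two triples, one and the same finite expression computes $Q$ at both. Each of the listed elements is an additive function of $d$, and by \eqref{weights} it lies in $M_a$ whenever $d\in D_a$. Since $M_aM_{a'}\subset M_{a+a'}$, changing one factor at a time gives
\begin{equation}\label{contraction}
d,d'\in D_\epsilon\ \text{ and }\ d-d'\in D_a\quad\Longrightarrow\quad Q(d)-Q(d')\in M_{a+\epsilon}.
\end{equation}

Let $m\in M_\epsilon$. The factorisations of $1+m$ with $d\in D_\epsilon$ are the fixed points of
\[
h:D_\epsilon\aro D_\epsilon,\qquad h(d)=\Theta^{-1}\big(m-Q(d)\big).
\]
By \eqref{contraction}, we have $h^r(d)-h^r(d')\in D_{(r+1)\epsilon}$ for all $d,d'\in D_\epsilon$. As $D_a=0$ for $a\ge g-1$, some iterate of $h$ is constant, and so $h$ has exactly one fixed point. This holds for all sufficiently small $\epsilon>0$, which proves existence and uniqueness in $D$.
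\end{proof}

\subsection{Conclusion: the structure of $\pi(X)$}

\begin{thm}\label{main}
Let $X$ be a smooth, connected and projective curve of genus at least two over an algebraically closed field of characteristic $p>0$. The homomorphism $\pi(X)\to\pi^{\et}(X)\times T$ is surjective. For each closed subgroup $\Delta\subset\pi^{\et}(X)$, the inverse image $K_\Delta$ of $\Delta\times\{1\}$ admits an isomorphism
\[
K_\Delta\simeq\Delta\star\FF
\]
compatible with the projections to $\Delta$. In particular,
\[
\ker\big(\pi(X)\to T\big)\simeq\pi^{\et}(X)\star\FF,\qquad
\ker\big(\pi(X)\to\pi^{\et}(X)\times T\big)\simeq\FF.
\]
\end{thm}

\begin{proof}
Surjectivity is Corollary \ref{surjective}. Given $(V,x)\in\Rep(\Delta\star\FF)$, pull $\ce_V$ back to $Y_\Delta\times_XS$ and to $Y_\Delta\times_XU$, and glue the first bundle to the second by the automorphism $c(x)$ of $V\ot R$. As $c$ is a point of $\Delta\star\FF$, this defines a $k$-linear tensor functor
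\[
\Psi:\Rep(\Delta\star\FF)\aro\VB(Y_\Delta).
\]
The restriction of $\Psi(V,x)$ to $X_\Delta^{\perf}$ is canonically $\ce_V$. So $\Psi$ is faithful, the fibre of $\Psi(V,x)$ at the base point is $V$, and by Proposition \ref{dictionary} we may regard $\Psi$ as a functor to $\Rep(K_\Delta)$. Moreover $\Psi(V,0)$ is the pull-back of $\ce_V$. By Tannakian duality it remains to prove that $\Psi$ is essentially surjective and full.

\emph{Essential surjectivity.} Let $\cv\in\VB(Y_\Delta)$, and suppose given an isomorphism $\ce_V\to\cv$ over $X_\Delta^{\perf}$. It lifts to a morphism over each of the affine schemes $Y_\Delta\times_XU$ and $Y_\Delta\times_XS$. The lifts are isomorphisms, since they are so modulo a nil ideal. Hence $\cv$ is glued from two copies of $\ce_V$ by an element of $1+\cn[S^*;\mathrm{End}\,V]$. Write this element as $(1+u)c(x)(1+u')$. Changing the two lifts by $1+u$ and $1+u'$ shows that $\cv\simeq\Psi(V,x)$.

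\emph{Fullness.} First let $\theta$ be an automorphism of $\Psi(V,x)$. As $H^0(\wt X^{\perf},\co)=k$, its restriction to $X_\Delta^{\perf}$ comes from a $\Delta$-linear automorphism $f$ of $V$. Put $x'=(fx_{b,i}f^{-1})$, so that $f$ is an isomorphism $(V,x)\to(V,x')$. Then
\[
\Psi(f)\circ\theta^{-1}:\Psi(V,x)\aro\Psi(V,x')
\]
is the identity on $X_\Delta^{\perf}$. It is therefore given by $1+u$ over $U$ and by $(1+u')^{-1}$ over $S$, with $u$, $u'$ as in Proposition \ref{birkhoff} and $c(x')=(1+u)c(x)(1+u')$. Uniqueness forces $x'=x$, $u=0$ and $u'=0$. So $f$ is an automorphism of $(V,x)$ and $\theta=\Psi(f)$.

For an arbitrary morphism $\theta:\Psi(V_1,x_1)\to\Psi(V_2,x_2)$, apply this to the automorphism $\left(\begin{smallmatrix}1&0\\\theta&1\end{smallmatrix}\right)$ of the direct sum, and take the lower left entry.
\end{proof}

\begin{rmk}
The quotient $T$ cannot be dispensed with. The group $\Hom(\pi(X),\mu_p)$ is the group of $p$-torsion line bundles on $X$, which is finite. But $\nw_1=k[E_1]$ with $E_1$ primitive, so $\Hom(\NW_1,\mu_p)$ is the additive group of $k$. Thus $\pi(X)$ has no $\NW_\ell$ as a quotient, and in particular is not isomorphic to $\pi^{\et}(X)\star\FF$.
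\end{rmk}

\section{Embedding problems and the commutator subgroup}\label{embedding}

We finish by checking that $\FF$ behaves towards finite local group schemes as a free pro-finite group of countable rank behaves towards finite groups.

\begin{lem}\label{lifting}
\begin{enumerate}
\item If $G\to Q$ is a surjection of finite group schemes, then every homomorphism $\NW_\infty\to Q$ lifts to $G$.
\item Every finite local group scheme $N$ is generated by the images of finitely many homomorphisms $\NW_\infty\to N$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Passing to identity components, we may assume that $G$ and $Q$ are local. Let $N$ be the kernel, and put $A_\ell=k[t^{1/p^\ell}]/(t)$.

We claim that every point of $Q(A_\ell)$ lifts to $G(A_m)$ for some $m\ge\ell$. Its fibre is an $N$-torsor over $A_\ell$. Choose an embedding $N\subset\mathrm{GL}_r$. As $A_\ell$ is local, the torsor is the pull-back of $\mathrm{GL}_r\to\mathrm{GL}_r/N$ along an $A_\ell$-point. The quotient is smooth, so this point, and hence the torsor, lifts to $k[[t^{1/p^\ell}]]$. The lift becomes trivial over $k[[t^{1/p^m}]]$ for large $m$, because the union of these rings is perfect. This proves the claim.

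A point of $Q(A_\ell)$ is a curve of length $p^\ell-1$ in $\co(Q)^*$, that is, a morphism of Hopf algebras $\cz(p^\ell-1)\to\co(Q)^*$. In these terms the map $Q(A_\ell)\to Q(A_{\ell+1})$ is composition with $v$. By Theorem \ref{ditters}, the morphism $\cz(p^\ell-1)\to\nw_\ell$ given by $Z_j\mapsto E_j^{(\ell)}$ restricts to an endomorphism of $\nw_\ell$ which is unitriangular on the free generators. That endomorphism is an automorphism, so there is a retraction of Hopf algebras $\rho:\cz(p^\ell-1)\to\nw_\ell$.

Now a homomorphism $\NW_\infty\to Q$ is given by some $\psi:\nw_\ell\to\co(Q)^*$. By the claim, $\psi\rho\,v^{m-\ell}$ lifts to a morphism $\cz(p^m-1)\to\co(G)^*$ for some $m$. The restriction of this lift to $\nw_m$ lifts $\psi\,v^{m-\ell}$, as required.

(2) Let $A$ be a finite local $k$-algebra and $\boldsymbol H_A$ the irreducible cocommutative Hopf algebra freely generated by the coalgebra $A^*$. By \cite[Section 8]{HdST25}, which rests on \cite[Theorem 2.16]{Ne74}, the spectrum of the Hopf dual of $\boldsymbol H_A$ is an amalgamated product of finitely many $\NW_\ell$. For $A=\co(N)$, the identity of $A^*$ extends to a surjection of Hopf algebras $\boldsymbol H_A\to A^*$. So $N$ is a quotient of that product.
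\end{proof}

\begin{cor}\label{problems}
Let $G\to Q$ be a surjection of finite group schemes with kernel $N$, and let $\psi:K_\Delta\to Q$ be a homomorphism.
\begin{enumerate}
\item If $N$ is local, then $\psi$ has a lift $K_\Delta\to G$ whose image contains $N$. In particular, this lift is surjective if $\psi$ is.
\item If $\Delta$ is a projective pro-finite group, then $\psi$ has a lift, whatever $N$ may be.
\end{enumerate}
\end{cor}

\begin{proof}
Identify $K_\Delta$ with $\Delta\star\FF$. The restriction of $\psi$ to $\Delta$ takes values in $Q_{\mathrm{red}}$. It lifts along the surjection $G_{\mathrm{red}}\to Q_{\mathrm{red}}$ in both cases, this surjection being an isomorphism in case (1). The homomorphism $\psi$ is non-trivial on only finitely many factors of $\FF$, and on these we lift it by Lemma \ref{lifting}(1). In case (1), use finitely many of the other factors to generate $N$. Send all the remaining factors to the identity.
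\end{proof}

Call a pro-finite group scheme \emph{projective} if its homomorphisms to finite group schemes lift along all surjections of finite group schemes.

\begin{cor}\label{commutator}
The commutator subgroup of $\pi(X)$ is isomorphic to
\[
[\pi^{\et}(X),\pi^{\et}(X)]\star\FF.
\]
It is projective, every finite local group scheme is a quotient of it, and its identity component is isomorphic to $\FF$.
\end{cor}

\begin{proof}
The largest abelian quotient of $\pi(X)$ is $\varprojlim_mJ[m]$ \cite{No83,An11}. Its local factor is $T$, because the isogenies $J^{1/p^n}\to J$ are cofinal among those with local kernel. So this quotient is $\Gamma^{\mathrm{ab}}\times T$, and the commutator subgroup is $K_\Delta$ with $\Delta$ the closed commutator subgroup of $\Gamma$. Its identity component is $K_{\{1\}}$. In view of Theorem \ref{main} and Corollary \ref{problems}, we only need the standard fact that $\Delta$ is projective, whose proof we recall.

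Let $\Delta'\subset\Delta$ be open and let $l$ be a prime. Then $H^2(\Delta',\ZZ/l)$ embeds in
\[
H^2_{\et}(X_{\Delta'},\ZZ/l)=\varinjlim H^2_{\et}(X',\ZZ/l),
\]
where $X'$ runs over the finite covers of $X$ dominated by $X_{\Delta'}$. For $l=p$ every term vanishes. For $l\ne p$ the transition maps multiply by the degree, and $l^\infty$ divides the index of $\Delta'$ in $\Gamma$, so the limit vanishes. Thus $\Delta$ has cohomological dimension at most one, and is projective by \cite[I.5.9]{Se97}.
\end{proof}

\begin{thebibliography}{ABETZ19}

\bibitem[Ab80]{Ab80} E. Abe, \emph{Hopf algebras}. Cambridge Tracts in Mathematics 74, Cambridge University Press, 1980.

\bibitem[An11]{An11} M. Antei, \emph{On the abelian fundamental group scheme of a family of varieties}. Israel J. Math. 186 (2011), 427--446.

\bibitem[ABETZ19]{ABETZ19} M. Antei, I. Biswas, M. Emsalem, F. Tonini and L. Zhang, \emph{Nori fundamental gerbe of essentially finite covers and Galois closure of towers of torsors}. Selecta Math. 25 (2019). arXiv:1706.00739.

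\bibitem[Ba26]{Ba26} G. Bassan, \emph{Finite group schemes as fundamental group schemes of smooth projective varieties}. Preprint arXiv:2608.27246.

\bibitem[BdS11]{BdS11} I. Biswas and J. P. dos Santos, \emph{Vector bundles trivialized by proper morphisms and the fundamental group scheme}. J. Inst. Math. Jussieu 10 (2011), 225--234.

\bibitem[BGH+18]{BGH18} C. Blakestad, D. Gvirtz-Chen, B. Heuer, D. Shchedrina, K. Shimizu, P. Wear and Z. Yao, \emph{Perfectoid covers of abelian varieties}. arXiv:1804.04455.

\bibitem[DW23]{DW23} Ch. Deninger and M. Wibmer, \emph{On the proalgebraic fundamental group of topological spaces and amalgamated products of affine group schemes}. arXiv:2306.03296.

\bibitem[Dit69]{Dit69} E. J. Ditters, \emph{Curves and exponential series in the theory of noncommutative formal groups}. Thesis, Nijmegen, 1969.

\bibitem[EHS08]{EHS08} H. Esnault, P. H. Hai and X. Sun, \emph{On Nori's fundamental group scheme}. Progr. Math. 265, Birkh\"auser, 2008, 377--398.

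\bibitem[HdS18]{HdS18} P. H. Hai and J. P. dos Santos, \emph{The action of the \'etale fundamental group scheme on the connected component of the essentially finite one}. Math. Nachr. 291 (2018), 1733--1742.

\bibitem[HdST25]{HdST25} P. H. Hai, J. P. dos Santos and D. V. Thinh, \emph{Singular varieties and infinitesimal non-commutative Witt vectors}. Preprint arXiv:2507.06768.

\bibitem[Ku06]{Ku06} M. Kumar, \emph{Fundamental group in nonzero characteristic}. arXiv:math/0610093.

\bibitem[Ku09]{Ku09} M. Kumar, \emph{The fundamental group of affine curves in positive characteristic}. arXiv:0903.4472.

\bibitem[Na84]{Na84} S. Nakajima, \emph{On Galois module structure of the cohomology groups of an algebraic variety}. Invent. Math. 75 (1984), 1--8.

\bibitem[Ne74]{Ne74} K. Newman, \emph{The structure of free irreducible, cocommutative Hopf algebras}. J. Algebra 29 (1974), 1--26.

\bibitem[No76]{No76} M. V. Nori, \emph{On the representations of the fundamental group}. Compositio Math. 33 (1976), 29--41.

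\bibitem[No82]{No82} M. V. Nori, \emph{The fundamental group-scheme}. Proc. Indian Acad. Sci. Math. Sci. 91 (1982), 73--122.

\bibitem[No83]{No83} M. V. Nori, \emph{The fundamental group-scheme of an abelian variety}. Math. Ann. 263 (1983), 263--266.

\bibitem[Pa07]{Pa07} C. Pauly, \emph{A smooth counterexample to Nori's conjecture on the fundamental group scheme}. Proc. Amer. Math. Soc. 135 (2007), 2707--2711.

\bibitem[Se97]{Se97} J.-P. Serre, \emph{Galois cohomology}. Springer, 1997.

\end{thebibliography}
\end{document}
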